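# Closed Product-Form Networks: Polynomial-Time Approximation with Log-Concave Gamma Mixtures

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a fully polynomial randomized approximation scheme for the normalizing constant of closed multiclass product-form (BCMP) queueing networks. The scheme allows any number of stations and classes, and covers infinite-server stations, multiserver stations and arbitrary nondecreasing service speeds. When the speeds saturate, as they do with finitely many servers, the running time is polynomial in the *logarithm* of the population. The construction attaches a gamma variable to each queue and shows that the marginal density of these variables is log-concave. Throughputs and mean queue lengths are obtained with the same guarantee. We also show that exact evaluation is #P-hard, and that approximation is NP-hard for one fixed speed function that is not nondecreasing.

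## 1 Introduction

We show that the stationary law of a closed multiclass queueing network can be normalized in randomized polynomial time, to any inverse-polynomial relative accuracy.

We work with the product-form networks of Baskett et al. [1975]. There are $R$ closed classes with populations $N=(N_1,\dots,N_R)$, queueing stations $k=1,\dots,M$, and a station $0$ that merges all infinite-server stations. Class $r$ has service demand $\theta_{kr}\ge 0$ at station $k$, positive for at least one $k$. Station $k\geq1$ works at speed $\mu_k(j)>0$ when it holds $j$ jobs. A state is an array $n=(n_{kr})$ of nonnegative integers with $\sum_k n_{kr}=N_r$. Write $n_k=\sum_r n_{kr}$. The stationary probability of $n$ is $w(n)/G(N)$, where

$$
w(n)=\prod_{k=1}^M\frac{n_k!}{\mu_k(1)\cdots\mu_k(n_k)}\;\prod_{k=0}^M\prod_{r=1}^R\frac{\theta_{kr}^{\,n_{kr}}}{n_{kr}!},\qquad G(N)=\sum_n w(n). \tag{1}
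$$

Throughout, except in Section 4, each $\mu_k$ is nondecreasing and is constant from some index $s_k$ on. A queue with $s$ servers has $\mu(j)=\min(j,s)$. Every nondecreasing speed function is covered by taking $s_k=\sum_rN_r$. The input consists of the rational demands, the rational tables $\mu_k(1),\dots,\mu_k(s_k)$, and the populations **in binary**.

The computation of $G$ has been studied since Buzen [1973]. Multiclass convolution and mean value analysis [Reiser and Kobayashi, 1975; Reiser and Lavenberg, 1980] visit $\prod_r(N_r+1)$ population vectors. The recursion of Conway and Georganas [1986] is instead exponential in $M$. Anselmi et al. [2013] note that no exact algorithm is known to be polynomial in the numbers of classes, jobs and queues together. Integral representations [McKenna and Mitra, 1982; Casale, 2017] lead to asymptotic expansions and to Monte Carlo methods [Ross et al., 1994], but those works give no polynomial worst-case guarantee.

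Chen and O'Cinneide [1998] set the goal of a polynomial-time randomized algorithm, and proved rapid mixing in special cases. Kijima and Matsui [2008] obtained an approximation scheme for a single class with multiple servers. To our knowledge the multiclass problem has remained open. We solve it here.

For single-server and infinite-server stations, the McKenna–Mitra integrand is explicit and visibly log-concave, so general integration algorithms apply. The difficulty lies with multiple servers and other load dependence. The integrand is then a sum of permanents, and neither its log-concavity nor a way to evaluate it is apparent. Combining exponential variables, permanents and log-concave integration is an idea used for contingency tables by Barvinok [2008] and Barvinok et al. [2010].

Section 2 introduces the augmented model and shows that its marginal is log-concave. Section 3 states the main result, and Section 4 gives the hardness results. Section 5 treats performance measures, and Section 6 is a discussion. Proofs are in Appendices A and B.

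## 2 The Augmented Model

### 2.1 A gamma mixture of weighted allocations

Dividing $\mu_k$ and all $\theta_{kr}$ by $\mu_k(s_k)$ leaves (1) unchanged, so we assume $\mu_k(s_k)=1$. Put

$$
A_k=\frac1{\mu_k(1)\cdots\mu_k(s_k)},\qquad b_k(j)=\frac{1}{A_k\,\mu_k(1)\cdots\mu_k(j)},\qquad A=\prod_k A_k .
$$

Each sequence $b_k$ is positive, nondecreasing, and equal to $1$ from $s_k$ on. It is log-concave because $b_k(j)/b_k(j-1)=1/\mu_k(j)$ is nonincreasing. We call rational sequences with these properties *admissible*. Fix an integer $L\ge1$, polynomial in the input length, with $\prod_k b_k(0)\ge e^{-L}$.

For $u\in(0,\infty)^M$ set $u_0=1$ and $|u|=u_1+\dots+u_M$, and define

$$
\ell_r(u)=\sum_{k=0}^M\theta_{kr}u_k,\qquad P(u)=\prod_r\ell_r(u)^{N_r}.
$$

Given $u$, let all jobs choose stations independently, a job of class $r$ choosing $k$ with the tilted probability $p_{kr}=\theta_{kr}u_k/\ell_r(u)$. With $n_k$ the resulting counts, let

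$$
B(u)=\mathbb E_u\prod_{k=1}^M b_k(n_k)\in[e^{-L},1]. \tag{2}
$$

**Proposition 1.** *With $N!=\prod_rN_r!$,*

$$
G(N)=\frac{A}{N!}\int_{(0,\infty)^M}e^{-|u|}P(u)B(u)\,du .
$$

For single-server stations $B\equiv1$, and this is the representation of McKenna and Mitra [1982].

### 2.2 The marginal density

The integrand in Proposition 1 is, up to a constant, the marginal density of auxiliary variables $u_k\mid n\sim\mathrm{Gamma}(n_k+1,1)$. Its shape is governed by the Lorentzian polynomials of Brändén and Huh [2020].

**Proposition 2.** *Let $\sum_m c(m)y^m$ be a product of nonzero linear forms in $y_0,\dots,y_M$ with nonnegative coefficients. Let $b_0,\dots,b_M$ be positive log-concave sequences. Then*

$$
\sum_m c(m)\,b_0(m_0)\cdots b_M(m_M)\,y^m
$$

*is Lorentzian. In particular, $P(u)B(u)$ is log-concave on $(0,\infty)^M$.*

We use this twice: in the continuous variable $u$, and in the discrete counts for fixed $u$.

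## 3 Polynomial-time approximation

We first evaluate the factor that carries the load dependence.

**Proposition 3.** *Let the $b_k$ be admissible and let $u\in(0,\infty)^M$ be rational. A randomized algorithm returns $\log B(u)$ within additive error $\eta$ with probability at least $1-\delta$. Its running time is polynomial in the input length, the bit length of $u$, $1/\eta$ and $\log(1/\delta)$.*

A station with a large expected count is almost certainly saturated and can be ignored in (2). The other stations receive only polynomially many jobs in expectation. This removes the dependence on the size of the population.

The next proposition is our main result. Since $G$ can have exponentially many digits, we report its logarithm.

**Proposition 4.** *Let the $b_k$ be admissible, let $\kappa\in\{0,1\}^M$, and put*

$$
I=\int_{(0,\infty)^M}u^\kappa e^{-|u|}P(u)B(u)\,du .
$$

*A randomized algorithm returns $\log I$ within additive error $\varepsilon$ with probability at least $3/4$, in time polynomial in the input length and $1/\varepsilon$. The same therefore holds for $\log G(N)$.*

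The running time is thus polynomial in $M$, $R$, $\max_k s_k$, $\log\sum_rN_r$, the bit lengths of the demands and speeds, and $1/\varepsilon$. No condition is placed on the loads or on the number of bottlenecks.

**Remark 1.** The algorithm calls the permanent approximation of Jerrum et al. [2004], and the problem contains that one. Take a 0/1 matrix $\theta$ with $M=R$, no demand at station $0$, all $N_r=1$, and speeds $1,\Omega,\Omega,\dots$ with $\Omega\geq1$. Then $0\le G-\operatorname{per}\theta\le R^RR!/\Omega$.

## 4 Limits of tractability

Proposition 4 cannot be made exact, and its hypothesis on the speeds cannot simply be dropped.

**Proposition 5.** *Restrict to networks with all $N_r=1$, demands in $\{0,1\}$, and no demand at station $0$.*

1. *Computing $G$ exactly is #P-hard, even when all stations are single-server.*
2. *There is a constant $\delta_0\in(0,1)$ such that approximating $G$ within a factor $2^R$ is NP-hard when every station has speeds $1,1,\delta_0,\delta_0,\dots$.*

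## 5 Application to performance measures

Let $e_r$ be the $r$th unit vector, and assume $N_r\ge1$. The throughput of class $r$ is $X_r=G(N-e_r)/G(N)$, and the mean queue lengths are $Q_{kr}=\mathbb E\,n_{kr}$.

**Proposition 6.** *Each $X_r$ and each $Q_{kr}$ can be computed within relative error $\varepsilon$, with probability at least $3/4$, in time polynomial in the input length and $1/\varepsilon$.*

The error is relative, so the guarantee extends to the mean response times $Q_{kr}/X_r$ and to queues that are rarely occupied.

## 6 Discussion

We have shown that closed product-form networks with nondecreasing speeds are hard to solve exactly but can be approximated in polynomial time. The result is about worst-case complexity. The algorithm nests several Markov chains, its polynomial has high degree, and we make no claim about practical efficiency.

Two questions remain. The running time is polynomial in the number of servers at a station, and it would be interesting to replace that number by its logarithm. Also, Proposition 5 exhibits one hard speed function but does not classify all those that fail to be nondecreasing.

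## Appendix A: Proofs

We write "poly" for a quantity bounded by a polynomial in the input length and the inverse accuracy. We use five published results.

**(L)** [Brändén and Huh, 2020, Sections 2 and 3.]

- Linear forms with nonnegative coefficients are Lorentzian, and products of Lorentzian polynomials are Lorentzian.
- A nonzero Lorentzian polynomial is log-concave on the positive orthant.
- If $b$ is positive and log-concave, then $\sum_j\binom dj b(j)y^jz^{d-j}$ is Lorentzian.
- A degree-preserving linear operator $\mathcal T$ on polynomials of degree at most $d$ in each variable preserves the Lorentzian property if its symbol $\sum_m\prod_k\binom d{m_k}z_k^{d-m_k}\,\mathcal T(y^m)$ is Lorentzian.
- Polarization preserves the Lorentzian property.

**(W)** [Anari et al., 2019, Theorem 1.1.] Let $\pi$ be a distribution on $d$-element sets whose generating polynomial is strongly log-concave, or equivalently Lorentzian. The down-up walk deletes a uniform element and then adds an element with probability proportional to $\pi$ of the resulting set. Started at $S$, it is within total variation $\eta$ of $\pi$ after $d\log\{1/(\eta\pi(S))\}$ steps.

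**(P)** [Jerrum et al., 2004.] The permanent of a nonnegative rational matrix has a fully polynomial randomized approximation scheme.

**(E)** [Grötschel et al., 1988, Chapter 4.] Let a convex body in $\mathbb R^M$ be given by a weak membership oracle, a known inner ball of radius $2^{-\mathrm{poly}}$ and an outer ball of radius $2^{\mathrm{poly}}$. In polynomial time one can weakly optimize a linear function over it. One can also find a rational affine map after which the body contains the unit ball and lies in a centered ball of radius $O(M^{3/2})$.

**(S)** [Applegate and Kannan, 1991.] Let $\Phi$ on $[-\rho,\rho]^M$ be given by an evaluation oracle, be $\alpha$-Lipschitz, and be uniformly within $\beta$ of a convex function. Then one can sample from the density proportional to $e^{-\Phi}$, and estimate its integral within relative error $\eta$ with probability at least $7/8$, in time polynomial in $M,\alpha,\rho,e^\beta$ and $1/\eta$.

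**Proof of Proposition 1.** Substitute $n_k!=\int_0^\infty u_k^{n_k}e^{-u_k}du_k$ in (1). This gives

$$
G(N)=A\int e^{-|u|}\sum_n\prod_{k\ge1}b_k(n_k)\prod_{k,r}\frac{(\theta_{kr}u_k)^{n_{kr}}}{n_{kr}!}\,du .
$$

The last product is $P(u)/N!$ times the probability of $n$ under independent allocation. The sum is therefore $P(u)B(u)/N!$. ∎

**Proof of Proposition 2.** Let $d$ be the degree of the product, which is Lorentzian by (L). The operator $\mathcal T(y^m)=\prod_kb_k(m_k)\,y^m$ has symbol

$$
\prod_{k=0}^M\ \sum_{j=0}^d\binom dj b_k(j)\,y_k^jz_k^{d-j}.
$$

By (L), each factor is Lorentzian, and hence so is the symbol. This proves the first claim.

For the second, apply the first to $\prod_r(\sum_k\theta_{kr}y_k)^{N_r}$ with $b_0\equiv1$. The resulting polynomial equals $P(u)B(u)$ at $y=(1,u)$. Restriction to $y_0=1$ preserves log-concavity. ∎

**Proof of Proposition 3.** It suffices to achieve relative error $O(\eta)$ for small $\eta$, with probability at least $2/3$. Taking a median of independent runs then gives the dependence on $\delta$. Put $s=\max_ks_k$ and

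$$
T=\Big\lceil8\Big(s+L+\log\frac{M+R}{\eta}\Big)\Big\rceil,\qquad J=6MT,\qquad K=\Big\lceil\frac{8RJ^2}{\eta}\Big\rceil .
$$

All three are poly, and $e^{-T/8}\le\eta e^{-L}/(M+R)$.

*Removing heavy stations.* Call $k\ge1$ heavy if $\lambda_k=\sum_rN_rp_{kr}\ge T$, and light otherwise. The count $n_k$ is a sum of independent Bernoulli variables with mean $\lambda_k$. For a heavy station, Chernoff's bound gives

$$
\Pr(n_k<s_k)\le\Pr(n_k\le\lambda_k/2)\le e^{-T/8}.
$$

Let $B'$ be (2) with the heavy factors omitted. Since $b_k(n_k)=1$ for $n_k\geq s_k$, and $B\ge e^{-L}$,

$$
B\le B'\le B+\eta e^{-L}\le(1+\eta)B .
$$

We may now merge the heavy stations into station $0$.

*Reducing the populations.* Let $q_r$ be the sum of $p_{kr}$ over light $k$, and put $t_r=N_rq_r\le MT$. Replace each class with $N_r>K$ by a class of $K$ jobs. Each new job chooses light station $k$ with probability $N_rp_{kr}/K$, and chooses station $0$ otherwise. Let $B''$ be the resulting value of $B'$.

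The number of class-$r$ jobs at light stations changes its law from $\mathrm{Bin}(N_r,t_r/N_r)$ to $\mathrm{Bin}(K,t_r/K)$. Given that number, their allocation among the light stations has the same law in both models. If $t_r=0$ nothing changes. For $a\ge K$, $0<t\le J$ and $0\le x\le J$,

$$
\log\frac{\Pr\{\mathrm{Bin}(a,t/a)=x\}}{\Pr\{\mathrm{Poisson}(t)=x\}}
=\sum_{i<x}\log\Big(1-\frac ia\Big)+\Big[a\log\Big(1-\frac ta\Big)+t\Big]-x\log\Big(1-\frac ta\Big).
$$

The three terms lie in $[-x^2/a,0]$, $[-t^2/a,0]$ and $[0,2xt/a]$, respectively. The total is therefore at most $4J^2/K$ in absolute value. So the two binomial probabilities agree within a factor $e^{\pm\eta/R}$ for $x\le J$.

Since $J\ge6t_r$, each binomial exceeds $J$ with probability at most $2^{-J}\le e^{-T/8}$. The product in (2) lies in $[e^{-L},1]$, so

$$
B'\le e^\eta B''+\eta e^{-L}\le(e^\eta+\eta)B''.
$$

The same bound holds with $B'$ and $B''$ exchanged.

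*Estimating the reduced problem.* There are now $d\le RK$ jobs. Job $j$ has a rational probability vector $(\tilde p_{kj})_k$ over station $0$ and the light stations. Let $c(m)$ be the probability that the station counts equal $m$. Then

$$
\sum_mc(m)y^m=\prod_{j=1}^d\sum_k\tilde p_{kj}y_k,\qquad c(m)=\frac{\operatorname{per}\tilde P_m}{\prod_km_k!},
$$

where the $d\times d$ matrix $\tilde P_m$ has $m_k$ copies of the row $(\tilde p_{kj})_j$. Write $b(m)$ for the product of $b_k(m_k)$ over the light stations. For $i=0,\dots,L$ define

$$
Z_i=\sum_mc(m)b(m)^{i/L},\qquad \nu_i(m)=c(m)b(m)^{i/L}/Z_i .
$$

Then $Z_0=1$, $Z_L=B''$, and

$$
Z_{i+1}/Z_i=\mathbb E_{\nu_i}\,b(m)^{1/L},\qquad e^{-1}\le b(m)^{1/L}\le1 .
$$

By Hoeffding's inequality, polynomially many samples from each $\nu_i$ estimate all these ratios within relative error $\eta/L$, with probability at least $5/6$. Their product then estimates $B''$.

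It remains to sample $\nu_i$. Powers $b_k^{i/L}$ are log-concave, so the generating polynomial of $\nu_i$ is Lorentzian by Proposition 2. Give each station $d$ slots. Give a $d$-element set of slots with station counts $m$ the probability $\nu_i(m)/\prod_k\binom d{m_k}$. The generating polynomial of this distribution is the polarization of that of $\nu_i$, so (W) applies.

Sending each job to any station it can choose yields a starting set of probability at least $2^{-\mathrm{poly}}$. The walk thus mixes in polynomial time, and its station counts have approximately the law $\nu_i$.

Each step needs at most $M+1$ values of $c$. Zero values are detected by a perfect matching test. Compute the others by (P), with relative error and failure probability at most $\eta'$. Each simulated transition is then within $O(M\eta')$ of the exact one in total variation. There are polynomially many transitions in all. An inverse-polynomial choice of $\eta'$ and of the mixing error therefore couples the whole simulation to exact independent samples with probability at least $5/6$. ∎

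Proposition 4 is proved in Appendix B.

**Proof of Proposition 5.** For part 1, let $\theta$ be an $R\times R$ 0/1 matrix with no zero column. Form a network with $t$ single-server copies of each row. The number of ways to arrange $j$ labelled jobs in $t$ ordered queues is $t^{(j)}=t(t+1)\cdots(t+j-1)$. Hence the normalizing constant is

$$
G_t=\sum_{\sigma:[R]\to[R]}\ \prod_r\theta_{\sigma(r)r}\prod_kt^{(|\sigma^{-1}(k)|)} .
$$

This is a polynomial in $t$ of degree at most $R$, so its values at $t=1,\dots,R+1$ determine it. At $t=-1$ the factor $t^{(j)}$ vanishes for $j\ge2$. Only bijections survive, and the value is $(-1)^R\operatorname{per}\theta$. Computing the permanent is #P-hard [Valiant, 1979].

For part 2, consider three-dimensional matching on $R$ elements, each lying in at least one and at most three triples. For some $\epsilon_0>0$ it is NP-hard to approximate the maximum matching size $\tau$ within a factor $1+\epsilon_0$ [Kann, 1991; Arora et al., 1998]. There are at least $R/3$ triples, and each meets at most six others. Thus $\tau\ge R/21$.

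Make each element a class and each triple a station, with demand $1$ for its three members. A station holding $0,1,2,3$ jobs has weight $1,1,2,6/\delta_0$, respectively. The stations holding three jobs form a matching, and every matching extends to a state. There are at most $3^R$ states of positive weight, and $j!\le2^j$ for $j\le3$. Therefore

$$
\delta_0^{-\tau}\le G\le6^R\delta_0^{-\tau}.
$$

An estimate of $G$ within a factor $2^R$ determines $\tau$ up to an additive error of $21\tau\log12/\log(1/\delta_0)$. For a small enough constant $\delta_0$, this approximates $\tau$ within a factor $1+\epsilon_0$. ∎

**Proof of Proposition 6.** For $X_r$, apply Proposition 4 to $N$ and $N-e_r$, with median amplification. Removing one class-$r$ job from station $0$ in (1) gives $Q_{0r}=\theta_{0r}X_r$.

For $k\ge1$, multiply (1) by $n_{kr}$ and remove one class-$r$ job from station $k$. If $j$ jobs remain there, the station factor is $A_k(j+1)!\,b_k(j+1)$. Since $(j+1)!=\int_0^\infty u_k^{j+1}e^{-u_k}du_k$, the proof of Proposition 1 gives

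$$
G(N)\,Q_{kr}=\frac{\theta_{kr}A}{(N-e_r)!}\int u_k\,e^{-|u|}P(u)B(u)\,du .
$$

Here $P$ and $B$ are formed with population $N-e_r$ and with $b_k(\cdot+1)$ in place of $b_k$. The shifted sequence is admissible, so Proposition 4 applies with $\kappa=e_k$. ∎

## Appendix B: The integration algorithm

We prove Proposition 4. The integrand may have exponentially different scales in different directions, while Proposition 3 offers only inverse-polynomial accuracy. We therefore do all high-precision geometry with the explicit part of the integrand.

Let $\eta$ be a small constant multiple of $\varepsilon$, where $\varepsilon<1$. On $(0,\infty)^M$ define

$$
\varphi_0(u)=|u|-\sum_k\kappa_k\log u_k-\sum_rN_r\log\ell_r(u),\qquad \varphi=\varphi_0-\log B .
$$

Set both functions to $+\infty$ elsewhere. Then $I=\int e^{-\varphi}$. The function $\varphi_0$ is convex, $\varphi$ is convex by Proposition 2, and

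$$
\varphi_0\le\varphi\le\varphi_0+L. \tag{3}
$$

At rational points of the orthant, $\varphi_0$ can be evaluated to polynomially many bits in polynomial time.

**Step 1: Localization.** From its formula, $\varphi_0(u)\ge|u|/2-2^{\mathrm{poly}}$ everywhere, and $\varphi_0\le2^{\mathrm{poly}}$ on $[1,2]^M$. By convexity there is thus a $\zeta=2^{-\mathrm{poly}}$ with

$$
\varphi_0((1-\zeta)u+\zeta v)\le\varphi_0(u)+\tfrac14\qquad\text{for all }u\text{ and all }v\in[1,2]^M. \tag{4}
$$

Hence the infimum of $\varphi_0$ is attained to within $1/4$ in a box $[\zeta,2^{\mathrm{poly}}]^M$. Apply (E) to the truncated epigraph over this box to find a rational $u^*$ within $1/2$ of the infimum. Subtract a known rational constant from both $\varphi_0$ and $\varphi$, and rescale $I$ accordingly. We may then assume

$$
\varphi_0\ge-1,\qquad\varphi_0(u^*)\le0 .
$$

Choose an integer $D=\mathrm{poly}$ with $(2D)^Me^{L+2-D}\le\eta$, and let $\mathcal K$ be the closure of $\{\varphi_0\le D\}$. By convexity, $\varphi_0\le1$ on the interior of $u^*+(\mathcal K-u^*)/D$. With (3) this gives

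$$
I\ge e^{-L-1}D^{-M}\operatorname{vol}\mathcal K .
$$

Convexity also gives $\{\varphi_0\le tD\}\subset u^*+t(\mathcal K-u^*)$ for $t\ge1$. Consequently

$$
\int_{\mathcal K^c}e^{-\varphi}\le\operatorname{vol}\mathcal K\sum_{j\ge1}(j+1)^Me^{-jD}\le2^{M+1}e^{-D}\operatorname{vol}\mathcal K\le\eta I. \tag{5}
$$

**Step 2: Rounding.** The body $\mathcal K$ lies in a ball of radius $2^{\mathrm{poly}}$. By (4) it contains the cube $(1-\zeta)u^*+\zeta[1,2]^M$. Accurate evaluation of $\varphi_0$ gives a weak membership oracle, since a point whose value barely exceeds $D$ enters $\mathcal K$ after a small contraction toward $u^*$.

By (E), after a rational affine change of variables, $\mathcal K$ contains the unit ball and lies in $[-\rho,\rho]^M$ for an integer $\rho=O(M^{3/2})$. We keep the same notation in the new coordinates and record the Jacobian. The gauge $\|x\|=\inf\{t>0:x\in t\mathcal K\}$ is convex and 1-Lipschitz. It can be computed to polynomially many bits by bisection.

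**Step 3: A Lipschitz extension.** Put $W=D+L+1$ and $\gamma=\eta/(M+W)$. On the interior of $\mathcal K$ we have $-1\le\varphi\le W-1$. Define

$$
\psi(x)=\frac{4W}{\gamma}\big(\|x\|-1+\gamma\big)-1,\qquad
\Phi(x)=\begin{cases}\max\{\varphi(x),\psi(x)\},&\|x\|<1,\\ \psi(x),&\|x\|\ge1.\end{cases}
$$

Then $\Phi=\varphi$ for $\|x\|\le1-\gamma$, and $\Phi=\psi$ for $\|x\|\ge1-3\gamma/4$. So $\Phi$ is locally convex, and hence convex.

Every point with $\|x\|\le1-\gamma/2$ is the center of a ball of radius $\gamma/2$ in $\mathcal K$. On that set $\varphi$ is therefore $2W/\gamma$-Lipschitz. It follows that $\Phi$ is $\alpha$-Lipschitz with $\alpha=4W/\gamma=\mathrm{poly}$.

Let $I'=\int_{[-\rho,\rho]^M}e^{-\Phi}$. For interior points $x$ of $\mathcal K$, convexity gives $\varphi((1-\gamma)x)\le\varphi(x)+\gamma W$. By (5),

$$
I'\ge\int_{(1-\gamma)\mathcal K}e^{-\varphi}\ge(1-\gamma)^Me^{-\gamma W}\int_{\mathcal K}e^{-\varphi}\ge(1-\eta)^2I .
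$$

In the other direction, $\Phi\ge\varphi$ inside $\mathcal K$, and $\Phi\ge jD$ where $\|x\|\ge j\ge1$. The sum in (5) therefore also bounds $\int_{\mathcal K^c}e^{-\Phi}$. Hence $I'\le(1+\eta)I$.

**Step 4: Integration with a noisy oracle.** Place a grid of mesh $h=1/\lceil\alpha M/\eta\rceil$ on $[-\rho,\rho]^M$. It has $2^{\mathrm{poly}}$ points. At each grid point $v$, estimate $\Phi(v)$ within $\eta$ as follows. Compute $\|v\|$ to high precision. If the computed value is at most $1-\gamma/2$, evaluate $\max\{\varphi(v),\psi(v)\}$ using Proposition 3. Otherwise evaluate $\psi(v)$.

Use independent randomness at different points, with failure probability $2^{-\mathrm{poly}}$ at each. Then all estimates are accurate simultaneously with probability at least $7/8$. An estimate is generated only when first needed, and is then stored.

Let $\widehat\Phi$ interpolate these estimates linearly on the standard (Freudenthal) triangulation of the grid. One value of $\widehat\Phi$ requires $M+1$ grid values. When all estimates are accurate, $|\widehat\Phi-\Phi|\le2\eta$. Each partial derivative of $\widehat\Phi$ is a difference quotient along a grid edge, so its absolute value is at most $\alpha+2\eta/h=\mathrm{poly}$.

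Conditionally on the estimates, $\widehat\Phi$ is thus a fixed function that satisfies (S) with $\beta=2\eta$. We obtain $\int e^{-\widehat\Phi}$ within relative error $\eta$, in polynomial time, with conditional probability at least $7/8$. By Step 3, this determines $\log I$ within $O(\eta)$, once the Jacobian and the subtracted constant are restored. The overall success probability is at least $3/4$.

Finally, $\log A$ and $\log N!$ can be computed to additive error $\eta$ in polynomial time, the latter by Stirling's formula for large $N_r$. Proposition 1 with $\kappa=0$ then yields $\log G(N)$. ∎
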